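# Frobenius–Ehresmann structures of higher rank and moduli of shtukas

Claude

*Autonomous unpublished manuscript*

**Abstract.** The purpose of the present paper is to classify the canonically polarized varieties in characteristic $p$ that carry a Frobenius–Ehresmann structure of infinite level modeled on a Grassmannian of $k^r$ other than a projective space, where $p\nmid 2r$. We prove that they are exactly the projective varieties that are finite étale over a component of a moduli stack of shtukas with one leg. Thus the geometric structure by itself produces a global function field and a moduli interpretation. This is a counterpart of the uniformization theorem of Kobayashi–Ochiai combined with the arithmeticity theorem of Margulis. As a consequence, such varieties exist if and only if the base field is not algebraic over $\mathbb F_p$.

## 1. Introduction

### 1.1. Review of the complex case

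Let $P=G/Q$ be an irreducible compact Hermitian symmetric space of rank at least $2$. Let $X$ be a complex projective manifold with ample canonical bundle and a $(G,P)$-structure. By the Aubin–Yau theorem and work of S. Kobayashi and T. Ochiai, $X$ is a quotient of the bounded symmetric domain dual to $P$ (cf. [KO], [McK]). By a theorem of G. A. Margulis, the covering group is arithmetic (cf. [Mar]). Up to finite coverings, $X$ is therefore a connected Shimura variety.

### 1.2. Previous work related to Frobenius–Ehresmann structures

Following Y. Hoshi's study of projective structures on curves (cf. [Hos]), Y. Wakabayashi introduced *$F^N$-$(G,P)$-structures* in characteristic $p$ (cf. [Wak1]). These are atlases of étale charts to $P$ whose transition functions are points of $G$ with coordinates in $\mathcal O_X^{p^N}$. A compatible system of them is an *$F^\infty$-$(G,P)$-structure*.

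One of the basic problems posed in [Wak1, §1.3] is to decide which varieties admit such structures. The results of [Wak1] and [Wak2] concern curves, Abelian varieties, simply connected varieties, rational curves, and Chern classes. As far as we know, no classification was available for varieties of general type of dimension greater than one, for any of the models in §1.1. In that case there is neither a universal covering domain nor a metric to work with.

### 1.3. Arithmeticity in characteristic $p>0$

Let $k$ be an algebraically closed field of characteristic $p$. Fix integers $a,b\ge2$, put $r:=a+b$, and assume $p\nmid 2r$. Let $G:=\mathrm{PGL}_r$, and let $P$ be the Grassmannian of $b$-planes in $k^r$.

The role of Shimura varieties will be played by moduli of Drinfeld's shtukas (cf. [Dri], [LRS], [Var]). Let $C$ be a smooth projective connected curve over $\mathbb F_p$. Let $\theta\in C(k)$ be *transcendental*, i.e., lying over the generic point of $C$. We write $\mathrm{Sht}_{C,\theta}$ for the moduli stack of adjoint shtukas on $C$ with a single leg at $\theta$, of type $P$ (cf. Definition 6.1.1). It is a smooth separated Deligne–Mumford stack of dimension $ab$.

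**Theorem A** (cf. Proposition 6.1.2, Theorem 6.2.1). *For a smooth projective variety $X$ over $k$, the following conditions are equivalent.*

1. *$K_X$ is ample and $X$ admits an $F^\infty$-$(G,P)$-structure.*
2. *$X$ is a finite étale covering of a connected component of $\mathrm{Sht}_{C,\theta}$ for some $(C,\theta)$.*

*Moreover, $\mathrm{Sht}_{C,\theta}$ carries a canonical $F^\infty$-$(G,P)$-structure, and every structure as in (1) is its pull-back by such a covering.*

**Theorem B** (cf. §6.3).

1. *Varieties as in Theorem A exist if and only if $k\neq\overline{\mathbb F}_p$.*
2. *For each such variety, $\Omega_X$ is nef, $H^0(X,\Omega_X)=0$, and $\dim H^1(X,T_X)=1$.*

The last equality contrasts with the rigidity of the complex examples (cf. [CV]). We do not treat projective spaces, the other Hermitian symmetric models, or varieties with non-ample $K_X$.

### 1.4. Method and organization of the present paper

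In §2 we prove that $\Omega_X$ is nef. This gives a numerical substitute for the curvature identity on the characteristic bundle in N. Mok's proof of metric rigidity (cf. [Mok]).

In §3 we show that a nonzero class in $H^1(X,T_X)$ defines a numerically flat bundle. The argument adapts the Mumford–Reider use of Bogomolov's inequality (cf. [Rei]).

In §4 we take the Zariski closure of the Frobenius descents of the monodromy bundle, an idea due to H. Esnault and V. Mehta (cf. [EM]). We prove that this closure is one-dimensional and descends to $\mathbb F_p$. This is the curve $C$.

In §5 we prove an analogue of non-archimedean superrigidity. The argument was suggested by Margulis's use of commuting subgroups.

In §6 we assemble the shtuka, and we construct examples using a properness theorem of E. Lau.

### 1.5. Notation and Conventions

Varieties are connected, and $F$ denotes the absolute Frobenius morphism. Let $Q\subset G$ be the stabilizer of a point of $P$, and let $\mathfrak g:=\mathrm{Lie}(G)=\mathfrak{sl}_r$. As $p\nmid 2r$, the Killing form is nondegenerate, all derivations of $\mathfrak g$ are inner, and $\mathrm{Aut}(\mathfrak g)=G\rtimes\mathbb Z/2$.

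A *$\mathfrak g$-bundle* is a bundle of Lie algebras that is étale locally isomorphic to $\mathfrak g\otimes\mathcal O$. We regard a $G$-bundle $E$ as a rank $r$ vector bundle with trivial determinant on a $\mu_r$-gerbe, and we use rational Chern classes. For a $G$-module $V$, the associated bundle is $V(E)$, and $\operatorname{ad}E:=\mathfrak g(E)$.

A bundle is *numerically flat* if it and its dual are nef. Stability always means slope stability. On a smooth projective $m$-fold, let slopes be defined by a numerically nonzero product $D_1\cdots D_{m-1}$ of nef classes. We use the following results of A. Langer.

* **(L1)** The Harder–Narasimhan quotients of a sufficiently high Frobenius pull-back of a torsion-free sheaf are strongly semistable ([La1, Theorem 2.7]).
* **(L2)** A strongly semistable sheaf of rank $\rho$ satisfies $(c_1^2-2\rho\,\mathrm{ch}_2)D_2\cdots D_{m-1}\ge0$ ([La1, Theorem 3.2]).
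* **(L3)** For an ample class $H$, semistable sheaves with a fixed Hilbert polynomial form a bounded family ([La1, §4]). A strongly semistable bundle with $\mathrm{ch}_1H^{m-1}=\mathrm{ch}_2H^{m-2}=0$ is numerically flat ([La2, §5]).

Also, if a $G$-bundle $E$ is strongly semistable for an ample class, then so is every $V(E)$ ([RR, Theorem 3.23]).

## 2. Positivity on the flag bundle

In §§2–5, we fix a smooth projective variety $X$ of dimension $n:=ab$, with $K_X$ ample, together with an $F^\infty$-$(G,P)$-structure. This section sets up the numerical tools.

### 2.1. Numerical classes

By [Wak1, §4.5], the structure amounts to the following data:

* $G$-bundles $E_N$ ($N\ge0$) with isomorphisms $F^*E_{N+1}\cong E_N$;
* an exact sequence $0\to B\to E_0\to A\to0$, with $B$ of rank $b$, whose Kodaira–Spencer map $T_X\to B^\vee\otimes A$ is an isomorphism.

Each local trivialization of $E_N$ ($N\geq1$) gives an étale chart to $P$. Put $H:=c_1(B)$, so that $K_X=rH$.

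Let $\pi:Y\to X$ parametrize complete flags $A_1\subset\dots\subset A_a=A$ and $B_1\subset\dots\subset B_b=B$. Put $d:=\dim Y$. Let $-\varepsilon_1,\dots,-\varepsilon_r$ be the classes of
$$A_1,\ A_2/A_1,\ \dots,\ A/A_{a-1},\ B_1,\ \dots,\ B/B_{b-1}.$$
Put $\omega_j:=\varepsilon_1+\dots+\varepsilon_j$, so that $\omega_a=H$. Note that $\Omega_Y$ is filtered by line bundles whose classes are roots $\varepsilon_i-\varepsilon_j$.

Let $\Xi\to X$ parametrize the pairs $(A_1,B_{b-1})$. On $\Xi$, put
$$\mathcal O(i,j):=(B/B_{b-1})^{i}\otimes A_1^{-j}.$$
The line bundle $\mathcal O(1,1)$ has class $\kappa:=\omega_1+\omega_{r-1}$, and its direct image on $X$ is $\Omega_X$.

The Chern classes of $E_0^{\otimes r}$ are divisible by all powers of $p$, so those of $E_0$ are numerically trivial. We thus obtain the following *proportionality principle*: polynomials in the $\omega_j$ satisfy the relations and push-forward formulas of the fundamental nef classes on the flag variety of $k^r$, and their degrees agree with those on the flag variety up to a common positive factor.

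Let $\gamma_j$ be the polynomial curve class with $\omega_i\gamma_j=\delta_{ij}$, and put $\gamma:=\gamma_a$. For $j\ne a$, the class $\gamma_j$ is that of a moving curve in a fiber of $\pi$. The class $\pi_*\gamma$ is a positive multiple of $H^{n-1}$.

Every divisor class on $Y$ has the form $\sum c_j\omega_j+M$, where $M$ comes from $X$ and is *primitive*, i.e., $MH^{n-1}=0$. Such an $M$ has degree zero on every polynomial curve class.

Replacing the $E_N$ by their duals exchanges $a$ and $b$. We refer to this as *duality*.

### 2.2. Nefness of the cotangent bundle

**Proposition 2.2.1.** *The bundle $\Omega_X$ is nef.*

*Proof.* By [Wak1, §4.6], every rational curve in $X$ is free. Since $K_X$ is ample, $X$ contains no rational curves.

Suppose that $f^*\Omega_X$ is not nef for some morphism $f:\Gamma\to X$ from a smooth projective curve, and fix $o\in\Gamma$. After composing $f$ with a power of Frobenius, (L1) gives a quotient $f^*B\to B''$ and a subbundle $A'\subset f^*A$ such that $\mathcal Hom(B'',A')$ is ample. After a further pull-back, $\mathcal Hom(B'',A')(-o)$ has $H^0\ne0$ and $H^1=0$.

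The bundle $f^*E_0$ has a subquotient that is an extension of $A'$ by $B''$. Moving $B''$ inside this subquotient gives a nontrivial deformation over $k[[t]]$ of the subbundle $f^*B\subset f^*E_0$, constant at $o$.

On the formal completion of the diagonal of $X\times X$, the $E_N$ define an isomorphism $\mathrm{pr}_2^*E_0\cong\mathrm{pr}_1^*E_0$. Hence $\mathrm{pr}_2^*B$ maps this completion to the completion of the Grassmann bundle of $E_0$ along the section $B$. This map is an isomorphism by the Kodaira–Spencer condition.

We therefore obtain a nontrivial deformation of $f$ over $k[[t]]$ fixing $f(o)$. Bend-and-break (cf. [Deb, Proposition 3.1]) now produces a rational curve in $X$, a contradiction. ∎

The bundles $A_j^\vee\otimes(B/B_{b-1})$ and $A_1^\vee\otimes(B/B_j)$ are quotients of $\pi^*\Omega_X$. Taking determinants, we obtain the nef classes
$$\omega_j+j\,\omega_{r-1}\quad(j<a),\qquad \omega_j+(r-j)\,\omega_1\quad(j>a).\tag{1}$$
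Let $\eta$ be their sum. It is a positive combination of all the $\omega_j$ with $j\ne a$. On the flag variety, it is the pull-back of an ample class under the $\mathbb P^1$-fibration that forgets the $a$-plane. Hence
$$\eta^d=0,\qquad \omega_j\eta^{d-2}\in\mathbb Q_{>0}\cdot\gamma\quad(j\neq a).\tag{2}$$

In particular, $\gamma$ is a product of nef classes. So a line bundle of negative $\gamma$-degree has no nonzero sections.

**Lemma 2.2.2.** *Let $\gamma'$ be a curve class on $Y$ that is a product of nef classes, and on which all roots have degree at most $2$. Let $N$ be a nef bundle and $L$ a line bundle with $L\gamma'\le-1$. Then all Frobenius pull-backs are injective on $H^1(Y,N^\vee\otimes L)$.*

*Proof.* Since $F_*\mathcal O_Y/\mathcal O_Y\subset F_*\Omega_Y$, it suffices to show that $F^{m*}(N^\vee\otimes L)\otimes\Omega_Y$ has no sections for $m\ge1$. A nonzero section would map the nef bundle $F^{m*}N$ nontrivially to a line bundle of $\gamma'$-degree at most $2-p^m<0$. This is impossible. ∎

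## 3. The opposite bundle

A class $\xi\in H^1(X,T_X)=\mathrm{Ext}^1(B,A)$ defines a $G$-bundle $W$ with an exact sequence
$$0\to A\to W\to B\to0.$$
In this section, we prove that $W$ is numerically flat when $\xi\neq0$. We then use it to control twisted differential forms.

### 3.1. A Reider-type lemma

Let $J$ be the $\mathbb Q$-span of the $\omega_j$ with $j\ne a,a+1$. On the flag variety, consider the fiber of the map forgetting the $a$-plane and the $(a+1)$-plane. Let $\Sigma$ be the product of its class with $\omega_{a+1}$, viewed on $Y$ and normalized so that $H^2\Sigma=1$. Then
$$J\Sigma=0,\qquad H\Sigma=\gamma':=\gamma+\gamma_{a+1}.$$
Roots have degree at most $2$ on $\gamma'$.

The class $\Sigma$ is a product of nef classes under the following condition; for $b\ge3$, this follows from (1).

$(*)$ *Either $b\ge3$, or all the $\omega_j$ are nef.*

**Lemma 3.1.1.** *Assume $(*)$. Let $0\to L\to V\to N\to0$ be a nonsplit extension on $Y$, where $N$ is a nef bundle and $L$ is a line bundle with class in $-H+J$. Then every torsion-free quotient of every $F^{m*}V$ has nonnegative $\gamma'$-degree.*

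*Proof.* Suppose not. By (L1), we may replace the extension by a Frobenius pull-back so that $V$ has a strongly $\gamma'$-semistable quotient $V''$ of negative degree. Let $\rho$ be its rank. The extension is still nonsplit by Lemma 2.2.2. The class of $L$ now lies in $-h+J$, where $h$ is a positive multiple of $H$. The map $L\to V''$ is nonzero because $N$ is nef.

*Step 1.* Pass to a smooth projective alteration on which $V''$ modulo torsion is locally free and the image of $L$ saturates to a subbundle $L(\Delta)$. Strong semistability for the pulled-back classes is preserved.

Both $N_0:=V''/L(\Delta)$ and $V''|_\Delta$ are quotients of pull-backs of $N$, so they are nef. Compute all products against $\Sigma$, rescaled so that $h^2=1$. Put
$$c_0:=c_1(N_0),\qquad c:=c_0+\Delta,\qquad u:=ch.$$
Against $\Sigma$ we have $c_1(V'')=c-h$, so $0\le u<1$.

Nefness gives $c_0^2-c_2(N_0)\ge0$ and $\Delta(c-h)\ge0$. Therefore
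$$2\,\mathrm{ch}_2(V'')\ \ge\ (\Delta-h)^2-c_0^2\ =\ 1-c^2+2\Delta(c-h)\ \ge\ 1-c^2 .$$
The Hodge index theorem gives $c^2\le u^2$. Together with (L2), this yields
$$1-u^2\ \le\ 2\,\mathrm{ch}_2(V'')\ \le\ \frac{(c-h)^2}{\rho}\ \le\ \frac{(1-u)^2}{\rho}.$$
Hence $u=0$ and $\rho=1$.

*Step 2.* Return to $Y$. By Step 1, $(V'')^{\vee\vee}=L(\Delta)$ for an effective divisor $\Delta$ with $\Delta\gamma'=0$. We have $\Delta\ne0$, since the extension is nonsplit.

Each component $\Delta_i$ satisfies $\Delta_i\gamma=0$. Also, $N|_{\Delta_i}\to L(\Delta)|_{\Delta_i}$ is generically surjective, so $(L+\Delta)\Delta_i\eta^{d-2}\ge0$. Summing and using (2), we get
$$\Delta^2\eta^{d-2}\ge h\Delta\eta^{d-2}\ge0 .$$

For the intersection form defined by $\eta^{d-2}$, the class $\eta$ is isotropic, is not in the radical, and is orthogonal to $\Delta$. The Hodge index theorem gives $\Delta^2\eta^{d-2}\le0$. Thus $H\Delta\eta^{d-2}=0$.

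Write $\Delta=\sum c_j\omega_j+M$ with $M$ primitive. Then $c_j=\Delta\gamma_j\ge0$ and $c_a=0$. By (2), the equality $H\Delta\eta^{d-2}=0$ forces all $c_j$ to vanish. So $\Delta$ has degree zero with respect to an ample combination of the $\omega_j$, a contradiction. ∎

**Corollary 3.1.2.** *Suppose that all the $\omega_j$ are nef. Let $V$ be a nef bundle with $c_1(V)\in J$, and $L$ a line bundle with class in $-H+J$. (They may be twisted, provided that $V\otimes L$ is not.) Then $H^1(Y,V\otimes L)=0$.*

*Proof.* The bundle $N:=V^\vee\otimes\det V$ is nef, and $V\otimes L=N^\vee\otimes(L\otimes\det V)$. Tensoring both $N$ and $L\otimes\det V$ with a positive power of $A_1^\vee$ removes any twist. A nonzero class would give a nonsplit extension of $\gamma'$-degree $-1$, contrary to Lemma 3.1.1. ∎

### 3.2. Numerical flatness

**Proposition 3.2.1.** *If $\xi\neq0$, then $V(W)$ is numerically flat for every $G$-module $V$, and all the $\omega_j$ are nef. Moreover, $\dim H^1(X,T_X)\le1$.*

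*Proof.* The Chern classes of $W$ equal those of $E_0$. So, by §1.5, the first assertion follows once $W$ is strongly semistable. Then $W$ is nef, and the $\omega_j$ are determinants of quotients of $\pi^*W$. By duality, we may assume $a\le b$.

*The case $b\ge3$.* By the Leray spectral sequence, $H^1(X,T_X)$ injects into $H^1(Y,B^\vee\otimes A/A_{a-1})$. So
$$0\to (A/A_{a-1})\otimes A_1^\vee\to (W/A_{a-1})\otimes A_1^\vee\to B\otimes A_1^\vee\to0\tag{3}$$
is nonsplit, and Lemma 3.1.1 applies. The middle term has $\gamma'$-degree zero, so it is strongly $\gamma'$-semistable. The bundle $A_{a-1}$ is filtered by line bundles of $\gamma'$-degree zero. Hence $\pi^*W$ is strongly $\gamma'$-semistable, and $W$ is strongly $H$-semistable.

*The case $a=b=2$.* Put $q:=p^m$, and let $M\subset F^{m*}W$ be a saturated subsheaf of positive $\gamma$-degree.

A rank one subsheaf of $F^{m*}B$ maps nontrivially on $Y$ to $(B/B_1)^q$, so it has degree $\le0$. Likewise, a rank one subsheaf of $F^{m*}A$ has degree $\le -q$. These facts and their duals show that $M$ has rank $2$ and injects into $F^{m*}B$.

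Thus $M$ defines a rational splitting of $F^{m*}W$. By Cramer's rule, its polar divisor $\Delta$ satisfies $\Delta\gamma<q$. We have $\Delta\ne0$, because $F^{m*}\xi\ne0$ by Lemma 2.2.2, applied to the line bundle of class $\varepsilon_3-\varepsilon_2$ with direct image $T_X$.

On each component $\Delta_i$, the leading coefficient of the splitting is a nonzero section of $F^{m*}T_X(\Delta)|_{\Delta_i}$. Since $T_X\cong\Omega_X(-2H)$, the class $q\kappa-2qH+\Delta$ is effective on $\pi^{-1}(\Delta_i)$.

Intersect with $\kappa^4$. By proportionality, $\pi_*\kappa^4=10H^2$ and $\pi_*\kappa^5=10H^3$. We obtain $(\Delta-qH)\Delta_iH^2\ge0$, and hence $\Delta^2H^2\ge q\Delta H^3$. The Hodge index theorem then gives $\Delta H^3\ge qH^4$, that is, $\Delta\gamma\ge q$. This is a contradiction.

*The dimension bound.* Write (3) as $0\to L\to V\to N\to0$. We now know that $V$ is nef, and it has $\gamma'$-degree zero. So $\mathrm{Ext}^1(V,L)=0$ by Lemma 3.1.1. Hence $\mathrm{Ext}^1(N,L)$ is a quotient of $\mathrm{Hom}(L,L)=k$. Since it contains $H^1(X,T_X)$, the proof is complete. ∎

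### 3.3. Extension of sections

Suppose that $\xi\ne0$. Let $\mathbf F\to X$ parametrize flags $\ell\subset\Pi$ consisting of a line and a hyperplane in $W$. Then $\Xi=\{\ell\subset A\subset\Pi\}\subset\mathbf F$.

The bundle $\mathcal O(i,j)$ extends to $\mathbf F$ as $(W/\Pi)^i\otimes\ell^{-j}$. For $i,j\ge0$ with $i\equiv j \pmod r$, its direct image on $X$ is $V_{i,j}(W)$, where $V_{i,j}$ is an induced $G$-module. We have $V_{1,1}=\mathfrak g$, and $V_{i,j}^G=0$ unless $i=j=0$.

**Proposition 3.3.1.** *For every numerically flat bundle $U$ on $X$, the restriction map*
$$H^0(X,U\otimes V_{i,j}(W))\to H^0(\Xi,U\otimes\mathcal O(i,j))$$
*is surjective. In particular, $H^0(U\otimes\Omega_X)\ne0$ implies $H^0(U\otimes\operatorname{ad}W)\neq0$.*

*Proof.* We first extend a given section to $\Xi':=\{\ell\subset A\cap\Pi\}$. The section defines a section of $U\otimes A_1^{-j}\otimes S^iB$ on $Y$.

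The kernel of $S^i(W/A_{a-1})\to S^iB$ is $(A/A_{a-1})\otimes S^{i-1}(W/A_{a-1})$. By Corollary 3.1.2, the section lifts to $U\otimes A_1^{-j}\otimes S^i(W/A_{a-1})$.

The lift is a section of $U\otimes\mathcal O(i,j)$ on the bundle over $Y$ of hyperplanes $\Pi\supset A_{a-1}$. That bundle maps onto the smooth variety $\Xi'$ via $\ell=A_1$, and the generic fiber is a product of flag varieties. So the lift descends to $\Xi'$, and it extends the given section.

Next, let $A^+\subset\pi^*W$ be the preimage of $B_1$. Let $Y^+\to Y$ parametrize the flags with $\ell\subset A^+\cap\Pi$. The direct image of $\mathcal O(i,j)$ on $Y$ is
$$M_{i,j}=\operatorname{coker}\big(S^{i-1}W\otimes S^{j-1}A^{+\vee}\to S^iW\otimes S^jA^{+\vee}\big).$$
It is a nef bundle with $c_1\in\mathbb Q\,\omega_{a+1}$.

The locus $\{\ell\subset A\}=Y\times_X\Xi'$ is a divisor in $Y^+$ with ideal $B_1^\vee\otimes\mathcal O(0,-1)$. The higher direct images of $\mathcal O(i,j-1)$ on $Y$ vanish. So the obstruction to extending a section from this divisor to $Y^+$ lies in
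$$H^1(Y,\,U\otimes B_1^\vee\otimes M_{i,j-1}).$$
Since $B_1^\vee$ has class $-H+\omega_{a+1}$, this group vanishes by the dual of Corollary 3.1.2. As before, the extended section descends along $Y^+\to\mathbf F$. ∎

## 4. The curve of Frobenius descents

In this section, we recover the pair $(C,\theta)$ from the bundles $E_N$.

### 4.1. Density of the monodromy

**Proposition 4.1.1.** *Let $V$ be a finite-dimensional $G$-module. For $N\gg0$, every invertible subsheaf $M\subset\pi^*V(E_N)$ with $M\gamma\ge0$ lies in $V^G\otimes\mathcal O_Y$.*

*Proof.* The module $V/V^G$ has no invariants. Its injective hull therefore has a filtration by induced modules $H^0(\lambda)$ with $\lambda\ne0$ (cf. [Jan, II.4.18]). So it suffices to exclude $M$ when $V=H^0(\lambda)$, where $\lambda=(\lambda_1\ge\dots\ge\lambda_r)$ and $\lambda_1>\lambda_r$.

Regard $Y$ as the bundle of complete flags of $E_0$ passing through $B$. Evaluation at the tautological flag gives a map
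$$M^{p^N}\to\pi^*V(E_0)\to L_\lambda .\tag{4}$$
This flag starts with $B_1$ and ends with $A/A_{a-1}$. Hence $L_\lambda\gamma=\lambda_r-\lambda_1<0$, and (4) must be zero.

Trivialize $E_N$ near a point $y$ at which $M\to\pi^*V(E_N)$ does not vanish. This gives an étale map $\phi$ from a neighborhood of $y$ to the flag variety. Modulo $\mathfrak m_y^{p^N}$, the map (4) is $\phi^*v$ for some nonzero $v\in H^0(\lambda)$. The vanishing order of $v$ at a point is bounded in terms of $\lambda$ alone. So (4) is nonzero for $N\gg0$, a contradiction. ∎

Apply this to the exterior powers of the simple module $\mathfrak g$ and to $\mathrm{Hom}(\bigwedge^2\mathfrak g,\mathfrak g)$. The invariants of the latter are spanned by the bracket. We obtain the following assertion.

**Corollary 4.1.2.** *For $N\gg0$, the bundle $\pi^*\operatorname{ad}E_N$ is $\gamma$-stable, $\operatorname{ad}E_N$ is $H$-stable, and $\mathrm{Hom}(\bigwedge^2\operatorname{ad}E_N,\operatorname{ad}E_N)=k$.*

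### 4.2. Infinitesimal deformations

**Proposition 4.2.1.** *The composite $H^1(\operatorname{ad}E_1)\xrightarrow{F^*}H^1(\operatorname{ad}E_0)\to H^1(T_X)$ is injective.*

*Proof.* By Cartier descent, $H^1(\operatorname{ad}E_1)$ injects into $\mathbb H^1$ of the de Rham complex of $\operatorname{ad}E_0$.

The subbundle $B$ filters $\operatorname{ad}E_0$, with graded pieces $T_X$, $\mathfrak l$, and $\Omega_X$. Here $\mathfrak l:=(\mathcal End A\oplus\mathcal End B)/\mathcal O_X$. The induced filtration of the de Rham complex has the $\mathcal O_X$-linear graded pieces
$$T_X,\qquad [\mathfrak l\to\Omega^1\otimes T_X],\qquad[\Omega^1\to\Omega^1\otimes\mathfrak l\to\Omega^2\otimes T_X],\qquad[0\to\Omega^1\otimes\Omega^1\to\Omega^2\otimes\mathfrak l\to\cdots],$$
together with complexes concentrated in degrees $\ge2$. It suffices to show that $\mathbb H^1$ vanishes for the second, third, and fourth of these.

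For the second complex,
$$\mathbb H^1=H^0\big((\mathcal EndA/\mathcal O)\otimes(\mathcal EndB/\mathcal O)\big).$$
This bundle is the direct image of a line bundle on $Y$ of class $\varepsilon_1-\varepsilon_a+\varepsilon_{a+1}-\varepsilon_r$. That class has $\gamma$-degree $-2$, so there are no sections.

For the other two complexes we work in a fiber $T=A\otimes B^\vee$. A $1$-cocycle of the third complex is a symmetric bilinear map $s:T\times T\to T$ with $s(v,-)\in\mathfrak l$ for all $v$. The value $s(x\otimes u,x'\otimes u')$ lies both in $A\otimes u'+x'\otimes B^\vee$ and in $A\otimes u+x\otimes B^\vee$. So
$$s(x\otimes u,\,x'\otimes u')=f\cdot x\otimes u'+g\cdot x'\otimes u$$
for rational functions $f,g$.

Since $a,b\ge2$, the two tensors on the right are independent outside a subset of codimension at least $2$. Hence $f$ and $g$ are polynomials. By degree and symmetry, $f=w(x'\otimes u)$ and $g=w(x\otimes u')$ for a unique $w\in T^\vee$. This says that the third complex is exact in degrees $0$ and $1$.

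A $1$-cocycle of the fourth complex is a linear map $v\mapsto w_v\in T^\vee$ such that $s_{w_v}(v',v'')$ is symmetric in $v$ and $v'$. Here $s_w$ denotes the map just described. Write $w(x,u;x',u'):=w_{x\otimes u}(x'\otimes u')$. The symmetry gives
$$w(x'',u'';x',u)\,x\equiv w(x,u;x',u'')\,x''\pmod{x'}.$$
Taking $x''=x$ shows that $w$ is symmetric in the $B^\vee$-variables. Taking $x''=x'$ shows that it is alternating in the $A$-variables. With the two factors exchanged, the same argument shows that $w$ is alternating in the $B^\vee$-variables. Since $p\ne2$, we get $w=0$. ∎

### 4.3. Construction of the curve

For a curve $C$ over $\mathbb F_p$ and a $k$-scheme $S$, put $\sigma:=\mathrm{id}_C\times F_S$ on $C\times_{\mathbb F_p}S$. Let $\Phi$ be the bijection of $C(k)$ induced by $F_C$. For a bundle $\mathcal L$ on $C\times_{\mathbb F_p}S$ and a point $y\in C(k)$, we have
$$(\sigma^*\mathcal L)_{\Phi y}=F^*(\mathcal L_y).$$
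A point of $C(k)$ is transcendental exactly when its $\Phi$-orbit is infinite.

**Theorem 4.3.1.** *There exist a smooth projective connected curve $C/\mathbb F_p$, a dense open subscheme $C^\circ\subset C_k$, a $\mathfrak g$-bundle $\mathcal L^\circ$ on $C^\circ\times_k X$, an isomorphism $\tau:\sigma^*\mathcal L^\circ\cong\mathcal L^\circ$ over the generic points of $C_k$, and a transcendental point $\theta\in C(k)$, with the following properties.*

1. *The fibers of $\mathcal L^\circ$ are stable and pairwise non-isomorphic as vector bundles.*
2. *For $N\gg0$, the point $\theta_N:=\Phi^{-N}\theta$ lies in $C^\circ$, and $\mathcal L^\circ_{\theta_N}\cong\operatorname{ad}E_N$.*
3. *Near $\theta$, the bundle $\sigma^{N*}\mathcal L^\circ$ is a deformation of $\operatorname{ad}E_0$ whose first-order class has nonzero image $\xi\in H^1(X,T_X)$.*

*Proof.* *Step 1: the closure.* Let $\mathfrak M$ be the algebraic stack of $\mathfrak g$-bundles on $X$, and put $e_N:=[\operatorname{ad}E_N]$. Let $\mathfrak M^\circ$ be the open substack of those $U$ that are stable, have the Hilbert polynomial of a trivial bundle, and satisfy $\mathrm{Hom}(\bigwedge^2U,U)=k$.

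Such a $U$ has trivial automorphism group scheme and is determined by its underlying vector bundle. By (L3), $\mathfrak M^\circ$ is an algebraic space of finite type. It contains $e_N$ for $N\gg0$.

The $e_N$ are pairwise distinct. Otherwise some $\operatorname{ad}E_N$ would be Frobenius periodic, hence strongly semistable. This is impossible, since $\Omega_X\subset\operatorname{ad}E_0$ has positive degree.

Let $Z$ be the union of the positive-dimensional components of the closure of $\{e_N\}$ in $\mathfrak M^\circ$. Frobenius pull-back defines a morphism $\Phi:\mathfrak M\to\mathfrak M$ with $\Phi(e_{N+1})=e_N$. It factors as the relative Frobenius morphism of $\mathfrak M$ followed by
$$\mathrm{Ver}:=F_{X/k}^*:\mathfrak M^{(1)}\to\mathfrak M.$$

The points $e_N$ are dense in $Z$ and form a single backward orbit. So $\Phi$ induces a dominant rational self-map of $Z$ that permutes the components cyclically. Label the components $Z_i$, $i\in\mathbb Z/h$, so that $e_N\in Z_N$ for $N\gg0$. They all have the same dimension. By continuity, $e_1$ lies in the closure of $Z_1$ in $\mathfrak M$.

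*Step 2: the dimension.* By Propositions 3.2.1 and 4.2.1,
$$1\le\dim Z_1\le h^1(\operatorname{ad}E_1)-h^0(\operatorname{ad}E_1)\le h^1(T_X)\le1 .$$
So $Z$ is one-dimensional, and $\mathfrak M$ is a smooth Deligne–Mumford curve near $e_1$. Also, the map $H^1(\operatorname{ad}E_1)\to H^1(T_X)$ is a bijection of one-dimensional spaces. In particular, the numerically flat bundle $W$ of §3 exists.

*Step 3: $\mathrm{Ver}$ is birational.* Let $U$ be the bundle at a geometric generic point of $Z$. All its Frobenius pull-backs are stable, so $U$ is numerically flat by (L3).

We claim that $H^0(U\otimes\Omega_X)=0$. If not, Proposition 3.3.1, applied over the extended base field, gives a nonzero map $U\cong U^\vee\to\operatorname{ad}W$. By semicontinuity, there is a nonzero map $\operatorname{ad}E_N\to\operatorname{ad}W$ for some large $N$. This map is an isomorphism by stability. Then $\operatorname{ad}E_0$ is semistable, which is false.

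Hence the $\mathfrak g$-bundle $U$ has at most one connection, and this remains true over the dual numbers. By Cartier descent, the geometric generic fiber of $\mathrm{Ver}:Z_{i+1}^{(1)}\dashrightarrow Z_i$ is a single reduced point.

*Step 4: descent.* Let $\widetilde Z$ be the smooth projective model of $Z$. By Step 3, $\mathrm{Ver}$ gives an isomorphism $\widetilde Z^{(1)}\cong\widetilde Z$. Equivalently, $\widetilde Z$ has a Frobenius-semilinear automorphism.

This automorphism acts on an ample line bundle. If the components have genus $\ne1$, take $K^{\pm1}$. In genus one, $\Phi^h$ has degree $>1$, so it has a fixed point; take the divisor given by its $\Phi$-orbit.

Apply Lang's theorem to the graded pieces of the section ring. We get $\widetilde Z=C_k$ for a curve $C/\mathbb F_p$, with $\Phi=F_C\times\mathrm{id}$. The curve $C$ is connected because the components are permuted transitively.

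The universal bundle on a dense open subscheme of $Z$ gives $\mathcal L^\circ$, and the definition of $\mathrm{Ver}$ gives $\tau$. Put $\theta:=\Phi^N(e_N)\in C(k)$ for $N\gg0$. Its orbit is infinite, and (1) and (2) hold.

Finally, $\sigma^{(N-1)*}\mathcal L^\circ$ defines a morphism from a neighborhood of $\theta_1$ to $\mathfrak M$, sending $\theta_1$ to $e_1$. It is birational onto the smooth curve of Step 2, so it is étale at $\theta_1$. This proves (3). ∎

### 4.4. Local models

For $y\in C(k)$, let $R_y\cong k[[t]]$ be the completed local ring of $C_k$ at $y$, and let $K_y$ be its fraction field. Let $\mathcal V_y$ be the pull-back of $\mathcal L^\circ$ to $X_{K_y}$.

A *model at $y$* is a $\mathfrak g$-bundle on $X_{R_y}$ with generic fiber $\mathcal V_y$. For $y\in C^\circ$, the bundle $\mathcal L^\circ$ gives the *standard model*. We use the following two observations.

* Applying $\sigma^*$ and $\tau$ *transports* a model at $y$ to a model at $\Phi y$. The special fiber is pulled back by $F$. For all but finitely many $y$, the standard model is transported to the standard model.
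* At $y\in C^\circ$, any model with semistable special fiber is the standard one. Indeed, the two differ by a power of $t$, by stability of the standard fiber. That power is trivial because both Killing forms are nondegenerate.

Write the model in Theorem 4.3.1(3) as $\operatorname{ad}\mathcal E$, where $\mathcal E$ deforms $E_0$. Put $\mathcal W:=\ker(\mathcal E\to A)$.

The special fiber of $\mathcal W$ is an extension of $B$ by $A$. Its class is the obstruction $\xi$ to lifting $B$ modulo $t^2$. So $\operatorname{ad}\mathcal W$ is a model at $\theta$ with special fiber $\operatorname{ad}W$. Transporting it gives
$$\mathcal L^\circ_{\Phi^m\theta}\cong F^{m*}\operatorname{ad}W\qquad(m\gg0).\tag{5}$$

## 5. Superrigidity at the closed points of $C$

The goal of this section is to extend $(\mathcal L^\circ,\tau)$ across the closed points of $C$ (cf. Theorem 5.4.2). The main tool is a foliation of $\Xi$ whose cotangent bundle has $\gamma$-degree zero. On $\Xi$, the class $\gamma$ is a positive multiple of $\kappa^{2r-3}H^{(a-1)(b-1)-1}$, so it is again a product of nef classes.

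### 5.1. The foliation by lines

Regard $\Xi$ as the bundle of flags $B'\subset B\subset B''\subset E_0$ of ranks $b-1$, $b$, $b+1$. Let $\mathbf L$ be the variety of flags of dimensions $b-1$ and $b+1$ in $k^r$. A local trivialization of $E_N$ gives, étale locally on $\Xi$, a smooth map $f$ to $\mathbf L$ of relative dimension one.

For $N\ge s$, the subring of $\mathcal O_\Xi$ generated by $\mathcal O_\Xi^{p^s}$ and $f^{-1}\mathcal O_{\mathbf L}$ does not depend on the trivialization. It defines a smooth projective variety $\Xi_s$, which is locally the $s$-th Frobenius twist of $\Xi$ over $\mathbf L$. The local description gives the following properties.

* **(a)** The map $\Xi\to\Xi_s$ is finite and flat, with fibers $\operatorname{Spec}k[u]/(u^{p^s})$. For $s\geq1$, the tangent line of a fiber maps onto $\mathrm{Hom}(B/B',B''/B)\subset T_X$.
* **(b)** The map $\Xi_s\to\Xi_{s+1}$ is the quotient by a foliation whose cotangent line bundle pulls back to the class $p^s\kappa$ on $\Xi$. This class has $\gamma$-degree zero.
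* **(c)** The line bundles $f^*K_{\mathbf L}$ glue to a line bundle $\nu$ that descends to every $\Xi_s$.
* **(d)** The composite $\Xi\to X\to X^{(s)}$ factors through $\Xi_s$.

### 5.2. Divisors of degree zero

**Proposition 5.2.1.** *Every prime divisor $\Delta\subset\Xi$ satisfies $\Delta\gamma>0$.*

*Proof.* Suppose that $\Delta\gamma=0$. Then $\Delta=\lambda+M$, where $\lambda=i\omega_{r-1}+j\omega_1$ with $i,j\ge0$, and $M$ is primitive. We have $(i,j)\ne(0,0)$, since a divisor pulled back from $X$ has positive degree.

On the model flag variety, the top power of $f^*K_{\mathbf L}$ is a nonzero multiple of a fiber of $f$, and $\mathcal O(i,j)$ has degree $-(i+j)$ on that fiber. By proportionality, $\Delta\,\nu^{\dim\Xi-1}\ne0$.

If $\Delta$ is pulled back from $\Xi_s$, then this integer is divisible by $p^s$, by (a) and (c). So there is a largest $s$ such that $\Delta$ is the pull-back of a divisor $\Delta_s\subset\Xi_s$.

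The divisor $\Delta_s$ is not invariant under the foliation in (b). Differentiating its local equations along that foliation shows that $(\Delta+p^s\kappa)|_\Delta$ is effective. Pull back to $Y$ and use (2). We obtain
$$0\le\Delta(\Delta+p^s\kappa)\eta^{d-2}=M^2\eta^{d-2}.$$

Let $\Sigma^\vee$ be the class corresponding to $\Sigma$ under duality. The push-forwards $\pi_*\Sigma$ and $\pi_*\Sigma^\vee$ correspond to the two Schubert planes of the Grassmannian. By proportionality, $\pi_*\eta^{d-2}$ is a positive combination of both, and $H^{n-2}$ lies in their span.

The Hodge index theorem gives $M^2\Sigma\le0$ and $M^2\Sigma^\vee\le0$. So both vanish, and $M^2H^{n-2}=0$. Hence $M$ is numerically trivial.

Now $r\Delta$ is cut out by a section of $M'\otimes\mathcal O(ri,rj)$, where $M'$ is a numerically trivial line bundle on $X$. By Proposition 3.3.1, $V_{ri,rj}(W)$ contains a numerically trivial invertible subsheaf.

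Let $V$ be the $\mathrm{Aut}(\mathfrak g)$-module induced from $V_{ri,rj}$. Consider the set of $y\in C^\circ$ for which $V(\mathcal L^\circ_y)$ contains such a subsheaf. It is closed, because $\mathrm{Pic}^\tau X$ is proper. It is infinite by (5). So it contains a component of $C^\circ$, and hence contains $\theta_N$ for infinitely many $N$. Since $V^G=0$, this contradicts Proposition 4.1.1. ∎

### 5.3. Semistable lattices

Fix $y\in C(k)$, and write $R=k[[t]]$, $K$, $\mathcal V$ for $R_y$, $K_y$, $\mathcal V_y$. The pull-back $\mathcal V_\Xi$ of $\mathcal V$ to $\Xi_K$ is geometrically $\gamma$-stable. Indeed, a destabilizing subsheaf would specialize to one at $\theta_N$, contrary to Corollary 4.1.2.

A *lattice* is a reflexive extension over $R$. We call a lattice on $\Xi_R$, or on $(\Xi_s)_R$, *semistable* if its reduction modulo $t$ is $\gamma$-semistable.

Langton's argument (cf. [HL, Theorem 2.B.1]) uses three properties of the polarization: the existence of Harder–Narasimhan filtrations, the discreteness of degrees, and positivity on prime divisors. By Proposition 5.2.1, it applies to $\gamma$. So semistable lattices exist.

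**Lemma 5.3.1.** *Let $\Lambda$ be a lattice in $\mathcal V_\Xi$. There is an integer $c$ such that every semistable lattice, multiplied by a suitable power of $t$, lies between $t^c\Lambda$ and $\Lambda$.*

*Proof.* We may assume that $\Lambda$ is semistable. Consider the category of $\gamma$-semistable torsion-free sheaves of degree zero on $\Xi$, taken modulo sheaves supported in codimension $\ge2$.

By Proposition 5.2.1, this category is abelian, its objects have finite length, and its Hom spaces are finite-dimensional. By Takeuchi's theorem (cf. [EGNO, Theorem 1.9.15]), it is the category of finite-dimensional comodules over a $k$-coalgebra.

The objects $\Lambda/t^m\Lambda$ thus define a free $R$-module $\Lambda^\flat$ of finite rank. Let $\mathfrak A\subset\mathrm{End}_R(\Lambda^\flat)$ be the $R$-subalgebra generated by the dual of the coalgebra. A semistable lattice $\Lambda'$ with $t^m\Lambda\subset\Lambda'\subset\Lambda$ defines a subobject of $\Lambda/t^m\Lambda$, namely the image of $\Lambda'/t^m\Lambda'$. So it defines an $\mathfrak A$-stable lattice in $\Lambda^\flat$. This assignment preserves and reflects inclusions.

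Suppose that $\Lambda^\flat_K$ is a simple $\mathfrak A_K$-module. Then $\mathfrak A$ is an order in a simple $K$-algebra. Its stable lattices are within bounded distance of those of a maximal order containing it. The latter are finite in number up to powers of $t$, so the assertion follows.

Otherwise, there is a nonzero proper saturated $\mathfrak A$-submodule $N\subset\Lambda^\flat$. The submodules $N+t^m\Lambda^\flat$ define lattices $\Lambda_m$. Each $\Lambda_m/\Lambda_{m+1}$ is a torsion-free sheaf on $\Xi$, of degree zero and of fixed rank strictly between $0$ and $r^2-1$. Multiplication by $t$ embeds each of these sheaves in the next.

By Proposition 5.2.1, they all have the same double dual. So the chain is stationary from some $m_0$ on. Then $\Lambda_{m_0}/\Lambda_{m_0+m}$ is flat over $R/t^m$ for all $m$. As in Langton's argument, the relevant Quot scheme of $\Lambda_{m_0}$ then surjects onto $\operatorname{Spec}R$. This contradicts the geometric stability of $\mathcal V_\Xi$. ∎

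### 5.4. Invariant lattices

Via $\tau$, the bundle $\mathcal V$ descends compatibly to every $(X^{(s)})_K$. So it is a module over the sheaf $\mathcal D_X$ of all differential operators on $X$.

**Proposition 5.4.1.** *The bundle $\mathcal V$ has a locally free $\mathcal D_X$-stable lattice.*

*Proof.* Fix a lattice $\Lambda$ on $X_R$, and use the same letter for its pull-back to $\Xi_R$.

By (d), $\mathcal V_\Xi$ descends to a $\gamma$-stable bundle on $(\Xi_s)_K$. Choose a semistable lattice there.

Pull-back along $\Xi_i\to\Xi_{i+1}$ preserves $\gamma$-semistability. Indeed, by (b), the second fundamental form of a maximal destabilizing subsheaf vanishes for slope reasons, so that subsheaf descends.

We thus obtain a semistable lattice $\Lambda_s$ on $\Xi_R$ that comes from $\Xi_s$. By Lemma 5.3.1, we may assume $t^c\Lambda\subset\Lambda_s\subset\Lambda$, with $c$ independent of $s$.

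Let $\epsilon:\mathrm{pr}_2^*\mathcal V\cong\mathrm{pr}_1^*\mathcal V$ be the descent datum on $X\times_{X^{(s)}}X$. Its pull-back to $\Xi\times_{\Xi_s}\Xi$ preserves $\Lambda_s$. Hence
$$t^c\,\epsilon(\mathrm{pr}_2^*\Lambda)\subset\mathrm{pr}_1^*\Lambda\qquad\text{on }\Xi\times_{\Xi_s}\Xi.\tag{6}$$

Rank one tensors span $T_X$. So there is a nonempty étale $X'\to X$ with $n$ sections of $\Xi$ over $X'$ whose tangent lines in (a) span $T_{X'}$. Let $\Gamma_i$ be the pull-back of $\Xi\times_{\Xi_s}\Xi$ along the $i$-th section. Composition of correspondences gives a map
$$\Gamma_1\times_{X'}\dots\times_{X'}\Gamma_n\to X'\times_{X'^{(s)}}X'.$$

Both sides are finite and flat of degree $p^{sn}$ over $X'$, with local fibers. The fibers on the left have embedding dimension at most $n$. The map on their tangent spaces surjects onto the $n$-dimensional tangent space on the right, so it is bijective. The map is therefore a closed immersion, and hence an isomorphism.

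Applying (6) $n$ times gives $t^{nc}\epsilon(\mathrm{pr}_2^*\Lambda)\subset\mathrm{pr}_1^*\Lambda$ over the generic point of $X$, for all $s$. By reflexivity, $t^{nc}\,\mathcal D_X\Lambda\subset\Lambda$. So $\mathcal D_X\Lambda$ is coherent. Its reduction modulo $t$ is an $\mathcal O_X$-coherent $\mathcal D_X$-module, hence locally free. Thus $\mathcal D_X\Lambda$ is locally free. ∎

**Theorem 5.4.2.** *If $\Phi^ey=y$ for some $e\geq1$, then $\mathcal V_y$ has a locally free lattice on which $\tau^e$ is an isomorphism.*

*Proof.* Let $\Lambda$ be as in Proposition 5.4.1. Let $\Lambda^{(m)}$ be its transport by $\tau^{em}$. These lattices are $\mathcal D_X$-stable. They all have the same determinant, because $\tau$ preserves the Killing form.

By the Brauer–Nesbitt argument, their reductions have the same Jordan–Hölder factors as $\mathcal D_X$-modules. Frobenius pull-back is an autoequivalence of the category of $\mathcal O_X$-coherent $\mathcal D_X$-modules, so $F^{e*}$ permutes these factors. They are therefore Frobenius periodic, hence numerically flat.

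Consequently, all the $\Lambda^{(m)}$ pull back to semistable lattices on $\Xi_R$. By Lemma 5.3.1 and the equality of determinants, they lie in a common lattice.

So $\Lambda':=\sum_{m\ge0}\Lambda^{(m)}$ is coherent and $\mathcal D_X$-stable, hence locally free. Its transport by $\tau^e$ is contained in $\Lambda'$ and has the same determinant. Therefore the two coincide. ∎

## 6. Moduli of shtukas

In this final section, we define $\mathrm{Sht}_{C,\theta}$ and prove Theorems A and B.

### 6.1. From shtukas to Frobenius–Ehresmann structures

Let $C$ be a smooth projective connected curve over $\mathbb F_p$, and let $\theta\in C(k)$ be transcendental. We work with adjoint bundles, so that the form of $G$ and the level need not be fixed in advance.

**Definition 6.1.1.** An *adjoint shtuka of type $P$ with leg $\theta$* over a $k$-scheme $S$ consists of:

* a vector bundle of Lie algebras $\mathcal L$ on $C\times_{\mathbb F_p}S$, such that $\sigma^*\mathcal L$ is a $\mathfrak g$-bundle near $\theta\times S$;
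* a reduction of $(\sigma^*\mathcal L)_\theta$ to $Q$, written as $(\sigma^*\mathcal L)_\theta=\operatorname{ad}E$ with $0\to B\to E\to A\to0$;
* an isomorphism of Lie algebras $\tau:\sigma^*\mathcal L\cong\mathcal L$ outside $\theta\times S$.

We require that $\tau$ identify $\mathcal L$ with the elementary modification of $\sigma^*\mathcal L$ along $B$. That is, if $\sigma^*\mathcal L=\operatorname{ad}\mathcal E$ locally, with $\mathcal E$ lifting $E$, then $\mathcal L=\operatorname{ad}\ker(\mathcal E\to A)$.

The stack of these objects is denoted by $\mathrm{Sht}_{C,\theta}$.

If $\mathbb F_q$ is the field of constants of $C$, then $(\mathcal L,\tau)$ is equivalent to a bounded $\mathrm{GL}_{r^2-1}$-shtuka for the $q$-Frobenius. Such shtukas form a separated Deligne–Mumford stack, locally of finite type (cf. [Var], [AH, §3]). The remaining data are relatively representable, separated, and of finite type. So $\mathrm{Sht}_{C,\theta}$ has the same properties.

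Its deformation theory is the usual one for shtukas. For a square-zero thickening $S\subset S'$, the morphism $F_{S'}$ factors through $S$. So $\sigma^*\mathcal L$ has a canonical lift to $S'$, and lifts of the shtuka correspond bijectively to lifts of $B$.

Thus $\mathrm{Sht}_{C,\theta}$ is smooth of dimension $ab$. For smooth $S$, the differential of $S\to\mathrm{Sht}_{C,\theta}$ is the Kodaira–Spencer map of $B$.

**Proposition 6.1.2.** *An étale morphism $X\to\mathrm{Sht}_{C,\theta}$ induces an $F^\infty$-$(G,P)$-structure on $X$. If $X$ is a proper algebraic space, then $K_X$ is ample.*

*Proof.* Put $U_N:=\mathcal L_{\Phi^{-N}\theta}$ for $N\ge1$. Since $\theta$ is not periodic, $\tau$ gives isomorphisms $F^*U_{N+1}\cong U_N$. Also, $F^*U_1=\operatorname{ad}E$. The reduction of $\operatorname{ad}E$ from $\mathrm{Aut}(\mathfrak g)$ to $G$ descends uniquely to each $U_N$. By étaleness, we obtain data as in §2.1.

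Now let $X$ be proper, and fix an ample line bundle $\mathcal O(1)$ on $C$. For $m\gg0$, put $V_m:=\mathrm{pr}_{X*}\mathcal L(m)$.

For a large finite subscheme $I\subset C$, this is a subbundle of $\mathrm{pr}_{X*}(\mathcal L(m)|_{I\times X})$. The latter is isomorphic to its Frobenius pull-back, so it becomes trivial on a finite étale covering. Hence $(\det V_m)^{-1}$ is semiample.

The intersection of $\sigma^*\mathcal L$ and $\mathcal L$ has quotient $T_X$ in the former and $\Omega_X$ in the latter. Comparing determinants gives
$$K_X^{\otimes2}\cong(\det V_m)^{\otimes(1-p)}.$$
So $K_X$ is semiample.

Suppose that $K_X$ has degree zero on a curve $\Gamma$. Then each $V_m$ becomes trivial on a finite covering of $\Gamma$. Two large values of $m$ give a presentation of $\mathcal L$. So, after such a covering, $\mathcal L$ is constant along $\Gamma$.

The bracket and $\tau$ vary in affine spaces, so they too are constant along $\Gamma$. They determine the reduction to $Q$ up to finitely many choices. Thus $\Gamma$ maps to a point of $\mathrm{Sht}_{C,\theta}$, contrary to étaleness. ∎

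### 6.2. From Frobenius–Ehresmann structures to shtukas

**Theorem 6.2.1.** *Let $X$ be a smooth projective variety with $K_X$ ample. Every $F^\infty$-$(G,P)$-structure on $X$ is induced by a finite étale morphism onto a connected component of some $\mathrm{Sht}_{C,\theta}$.*

*Proof.* Take $(C,\theta,\mathcal L^\circ,\tau)$ from Theorem 4.3.1. We choose a lattice in each $\mathcal V_y$, one $\Phi$-orbit at a time. On all but finitely many orbits, the standard models are compatible with $\tau$, and we keep them. The remaining orbits are of three kinds.

*Finite orbits.* Take the lattice of Theorem 5.4.2. Multiply it by a power of $t$ so that it is closed under the bracket, and transport it around the orbit.

*The orbit of $\theta$.* At $\theta_N$ for $N\ge1$, take the transport of the standard model at $\theta_{N'}$, for $N'\gg0$. At $\Phi^m\theta$ for $m\ge0$, take the transport of $\operatorname{ad}\mathcal W$.

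By §4.4, almost all of these models are standard. The map $\tau$ is an isomorphism at every point of the orbit except $\theta$. At $\theta$ it is the elementary modification along $B$.

*Other infinite orbits.* Far enough forward in such an orbit, the standard models are compatible with $\tau$. Their special fibers are then numerically flat by (L3). We move backwards by induction.

Suppose that we have a model at $y$, with numerically flat special fiber $U$, whose transports are eventually standard. Via $\tau$, the bundle $\mathcal V_y$ is a Frobenius pull-back. So it has a canonical connection $\nabla$ along $X$.

Suppose that $\nabla$ has a pole along $t=0$ with respect to this model. Its leading coefficient is a nonzero section of $U\otimes\Omega_X$. Proposition 3.3.1 then gives a nonzero map $U\to\operatorname{ad}W$. By (5), its Frobenius pull-backs are nonzero maps
$$\mathcal L^\circ_{\Phi^my}\to\mathcal L^\circ_{\Phi^m\theta}\qquad(m\gg0).$$
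By Theorem 4.3.1(1), this forces $y=\theta$, which is excluded.

So $\nabla$ is regular. By Cartier descent, our model is the transport of a model at $\Phi^{-1}y$, and the special fiber of the latter is again numerically flat. This completes the induction. Far enough backward, the resulting models are standard by §4.4.

Only finitely many standard models have been changed. So the chosen lattices glue to an adjoint shtuka over $X$.

For $N\gg0$, the $\mathfrak g$-bundle $\operatorname{ad}E_N$ has no nontrivial automorphisms. Hence the data attached to this shtuka in §6.1 are the given $E_N$ and $B$. In particular, the classifying morphism $X\to\mathrm{Sht}_{C,\theta}$ is étale.

Since $X$ is proper and $\mathrm{Sht}_{C,\theta}$ is separated, this morphism is finite. Its image is a connected component. ∎

Proposition 6.1.2 and Theorem 6.2.1 together prove Theorem A.

### 6.3. Existence of proper components

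**Proposition 6.3.1.** *Let $C=\mathbb P^1_{\mathbb F_p}$, and let $\theta\in k$ be transcendental over $\mathbb F_p$. Then some smooth projective variety is étale over $\mathrm{Sht}_{C,\theta}$.*

*Proof.* Let $D$ be a central division algebra of degree $r$ over $\mathbb F_p(C)$, with invariant $1/r$ at $r^2$ finite places and split elsewhere.

Choose a covering $\widetilde C\to C$ of degree $r$ that is totally ramified at these places and at $\infty$. Its function field embeds in $D$. Let $\mathscr D$ be a maximal order containing $\mathcal O_{\widetilde C}$.

*A proper stack.* Consider the $\mathscr D$-shtukas $(\mathcal M,\tau)$ of rank one with two legs, of the following types. The leg at $\infty$ has type $(1^a,0^b)$, so $\tau$ is regular there. The leg at $\theta$ has type $(0^b,(-1)^a)$.

We use Lau's criterion ([Lau, Theorem A]; see also [CKP, §1]). For legs outside the ramification locus, of dominant types $\lambda_i$ with total degree zero, the moduli stack modulo an idèle of positive degree is proper if
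$$\sum_x[m\cdot\mathrm{inv}_xD]>\sum_i\sum_{j\le r-m}\lambda_{i,j}\qquad(0<m<r).$$
Here $[-]$ denotes the representative in $[0,1)$. In our case, the left side is at least $r$ and the right side is at most $a$.

So the stack is proper. After adding a sufficiently deep level structure away from $\infty$, we obtain a proper algebraic space over $k$.

*Removing the leg at $\infty$.* Let $\varpi$ be a uniformizer at $\infty$. Let $X'$ be the closed subspace on which $\psi:=\varpi^{-a}\tau^r$ is regular at $\infty$. On $X'$, a determinant count shows that $\psi$ is an isomorphism at $\infty$.

Over a square-zero thickening, a lift of $(\mathcal M,\tau)$ is a pair consisting of a lift of the modification at $\theta$ and a lift of the completion $(\widehat{\mathcal M},\tau)$ at $\infty$.

The pair $\sigma^{r*}(\widehat{\mathcal M},\tau)$ has a canonical lift. Via $\psi$, this is a lift of $(\widehat{\mathcal M},\tau)$, and it satisfies the condition defining $X'$. Conversely, any lift satisfying that condition is identified with the canonical one by its own $\psi$.

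So deformations within $X'$ correspond exactly to lifts of the modification at $\theta$. Thus $X'$ is smooth, and its Kodaira–Spencer map at $\theta$ is an isomorphism.

Let $\mathcal L$ be the trace-zero part of $\mathcal End_{\mathscr D}(\mathcal M)$. At $\infty$, the map $\tau^r$ is an isomorphism on $\mathcal L$. Replace $\mathcal L$ there by the sum of its transports under $1,\tau,\dots,\tau^{r-1}$, multiplied by a power of $\varpi$ that makes it closed under the bracket.

Then $\tau$ is an isomorphism at $\infty$. The new sheaf is locally free, because its reduction modulo $\varpi$ is isomorphic to its own Frobenius pull-back. We have obtained an étale morphism $X'\to\mathrm{Sht}_{C,\theta}$. By Proposition 6.1.2, $X'$ is projective.

*Non-emptiness.* Choose distinct points $y_1,\dots,y_a\in\widetilde C(k)$ above $\theta$, and let $\widetilde\infty$ be the point above $\infty$. By Lang's theorem for the Jacobian of $\widetilde C$, there is a line bundle $\mathcal N$ on $\widetilde C_k$ with
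$$\sigma^*\mathcal N\cong\mathcal N(y_1+\dots+y_a-a\widetilde\infty).$$
Then $\mathcal N\otimes_{\mathcal O_{\widetilde C}}\mathscr D$ is a $\mathscr D$-shtuka of the required type. At $\infty$, its $\tau^r$ is $\varpi^a$ times an isomorphism. With any level structure, it gives a point of $X'$. ∎

*Proof of Theorem B.* If $k=\overline{\mathbb F}_p$, then no curve over $\mathbb F_p$ has a transcendental $k$-point. So there are no examples, by Theorem 4.3.1. For every other $k$, examples are provided by Propositions 6.3.1 and 6.1.2. This proves (1).

For (2), nefness is Proposition 2.2.1. The equality $h^1(T_X)=1$ follows from Proposition 3.2.1 and Theorem 4.3.1(3). Finally, some Frobenius pull-back of $\operatorname{ad}W$ is stable by (5), so $H^0(\operatorname{ad}W)=0$. Proposition 3.3.1 with $U=\mathcal O_X$ then gives $H^0(\Omega_X)=0$. ∎
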